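# Liouville integrability on every symplectic leaf: spin Calogero–Moser, Gaudin and Hitchin systems, and two index conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spectral invariants of the spin Calogero–Moser, Gaudin and tame Hitchin systems form a complete set of integrals on every symplectic leaf, in every Lie type. For Hitchin systems we also allow poles with diagonalizable irregular part, and we show that generic level sets are open subsets of abelian varieties. For arbitrary double poles, completeness is false. The method gives a case-free proof of Elashvili's conjecture and proves the Panyushev–Yakimova conjecture on the index of periodic contractions. It also gives polynomial integrability of geodesic flows on a new class of homogeneous spaces.

## 1. Introduction

Let $G$ be a connected complex reductive group of rank $r$. Let $T\subset B$ be a maximal torus and a Borel subgroup, with Lie algebras $\mathfrak h\subset\mathfrak b\subset\mathfrak g$. We identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form $(\ ,\ )$. Let $\chi=(f_1,\dots,f_r)$ be the basic invariant polynomials. An adjoint orbit $O$ has the symplectic form $\omega_O([A,x],[A',x])=(x,[A,A'])$.

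The *spectral invariants* of a Lax operator $L(z)$ are the functions $f_j(L(z))$. Commuting functions on a connected symplectic manifold of dimension $2n$ are *complete* if $n$ of them are independent on a dense open set.

Completeness is usually proved on generic leaves by counting spectral invariants. On special leaves the invariants satisfy relations that are not known in general, and the count breaks down. Yet many models of interest, including the spinless Calogero–Moser system, live on special leaves.

### Previous results

**Spin Calogero–Moser systems.** Li and Nie [LN] proved completeness on generic leaves for the rational, trigonometric and elliptic systems of Li and Xu [LX]. Type A was treated through spectral curves in [KBBT]. Reshetikhin [Re] proved degenerate integrability of the standard rational and trigonometric systems, using other integrals.

**Hitchin systems.** Integrability is known in the following cases:

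- without poles [Hi, Fa];
- on generic leaves [Bot, Ma];
- for cotangent bundles of parahoric moduli, which correspond to Richardson residues [BKV];
- for classes of nilpotent residues in types B and C [WWW];
- on all tame leaves for $GL_n$, by recent work of Lee and Lee [LL], who also construct a proper model.

**Argument shift.** The Mishchenko–Fomenko functions are $f_j(\xi+za)$, for a fixed regular $a$. By Bolsinov's criterion [Bol], their completeness on the orbit of $x$ for some $a$ is equivalent to *Elashvili's conjecture* $\operatorname{ind}\mathfrak g_x=r$. Here the index of a Lie algebra is the minimal dimension of a coadjoint stabilizer.

This conjecture was verified for classical algebras by Yakimova [Y1] and for exceptional ones by computer [dG]. Charbonnel and Moreau [CM] gave an almost general proof. Panyushev and Yakimova [PY1] note that it has no fully conceptual proof. They deduce from it completeness on all orbits for generic $a$. For arbitrary regular $a$ they treat regular and closed orbits.

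### Results

**Theorem A.** *For every simple $\mathfrak g$ and every rational, trigonometric or elliptic spin Calogero–Moser system of [LX], the spectral invariants are complete on every symplectic leaf. In the trigonometric and elliptic cases, every level set is Lagrangian.*

Let $C$ be a compact Riemann surface and $D=\sum m_iz_i$ an effective divisor. A Higgs bundle is a $G$-bundle $E$ with a section $\phi$ of $\operatorname{ad}E\otimes\Omega_C(D)$. The polar part of $\phi$ at $z_i$ defines a coadjoint orbit $O_i$ of $G(\mathbb C[t]/t^{m_i})$.

Call $O_i$ *admissible* if it contains an element $dQ+\xi\,dt/t$, where $Q\in t^{-1}\mathfrak h[t^{-1}]$ and $\xi$ is any element of $\mathfrak g$ commuting with $Q$. At a simple pole every orbit is admissible.

**Theorem B.** *Let $M$ be a symplectic leaf of the moduli space of stable Higgs bundles with only central automorphisms. Suppose that its orbits $O_i$ are admissible. Then:*

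*(a) Every fibre of the Hitchin map on $M$ is Lagrangian. In particular, the Hitchin Hamiltonians are complete on $M$.*

*(b) Every component of a generic fibre is a Zariski open subset of an abelian variety, on which the flows are linear.*

Admissibility cannot be dropped: §6 gives a counterexample with a double pole.

**Theorem C.** *Let $a\in\mathfrak g$ be any regular element, let $z_1,\dots,z_n\in\mathbb C$ be distinct, and let $O_1,\dots,O_n$ be arbitrary adjoint orbits. The spectral invariants of*
$$L(z)=a+\sum_i\frac{\xi_i}{z-z_i}$$
*are complete on $O_1\times\dots\times O_n$, and every level set is Lagrangian.*

Let $\theta$ be an automorphism of $\mathfrak g$ of finite order $m$, with eigenspace grading $\mathfrak g=\mathfrak g_0\oplus\dots\oplus\mathfrak g_{m-1}$. The *periodic contraction* $\mathfrak g_{(0)}$ is obtained by keeping the brackets $[\mathfrak g_i,\mathfrak g_j]$ with $i+j<m$ and setting the others to zero.

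**Theorem D.** *(a) $\operatorname{ind}\mathfrak g_x=r$ for every $x\in\mathfrak g$.*

*(b) $\operatorname{ind}\mathfrak g_{(0)}=r$ for every $\theta$.*

In (a) only the proof is new. It uses no classification. Part (b) is Conjecture 3.1 of [PY3], proposed there as a generalization of Elashvili's conjecture. It was known for $m\le3$, for $\mathfrak{so}_N$ and $G_2$, for inner automorphisms of $\mathfrak{sl}_n$, and in some further cases [PY3, Y2].

**Theorem E.** *Let $K\subset G_c$ be compact connected groups. Suppose there is a chain $\operatorname{Lie}G_c=\mathfrak k_0\supset\dots\supset\mathfrak k_n=\operatorname{Lie}K$ in which $\mathfrak k_i$ is the fixed algebra of a finite-order automorphism $\theta_i$ of $\mathfrak k_{i-1}$, with $\theta_i^2=1$ for $i<n$. Then the geodesic flow of every normal metric on $G_c/K$ is Liouville integrable by analytic integrals polynomial in the momenta.*

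*For simple $G_c$, this covers every $K$ of maximal rank, except possibly type $4A_2$ in $E_8$.*

Bolsinov and Jovanović [BJ] conjectured such integrability for all $K$. Earlier cases are in [BJ, DGJ, Jo, My]. We do not prove their full conjecture.

### Method

Restrict $L(z)$ to a level set and pull back the symplectic form of its orbit. We show that this 2-form is holomorphic in $z$, with the correct value even where $L(z)$ falls into a smaller orbit. The residue theorem then shows that the level set is isotropic, and no counting is needed.

The use of Borel reductions follows Ginzburg's proof that the global nilpotent cone is Lagrangian [Gi]. Residue formulas for symplectic forms of Lax systems go back to Krichever and Phong [KP]. Lemma 1(c) is the classical isotropy of orbital varieties [CG, §3.3].

## 2. The orbit form on isospectral families

Let $F\supset\mathbb C$ be a field with two commuting $\mathbb C$-linear derivations $\partial_1,\partial_2$. They extend uniquely to the algebraic closure $\bar F$. Elements killed by both are called *constant*. The constants of $\bar F$ form an algebraically closed field.

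Call $x\in\mathfrak g(F)$ *isospectral* if $\chi(x)$ is constant. Every fibre of $\chi$ is a finite union of orbits [Ko], and every orbit meets $\mathfrak b$. So an isospectral element has the form
$$x=\operatorname{Ad}_gx_0,\qquad g\in G(\bar F),\quad x_0\in\mathfrak b(\bar F)\ \text{constant}.\tag{1}$$
The linear equations $\partial_ix=[A_i,x]$ are therefore solvable over $\bar F$, and hence over $F$. Put
$$\kappa(x)=(x,[A_1,A_2])=-(\partial_1x,A_2)=(A_1,\partial_2x).\tag{2}$$
The last two expressions show that $\kappa(x)$ is independent of the choice of $A_1$ and $A_2$. In particular, it is unchanged by field extension. We write
$$d(x,g^{-1}dg)=\partial_1(x,g^{-1}\partial_2g)-\partial_2(x,g^{-1}\partial_1g).$$

**Lemma 1.** *Let $x$ be isospectral.*

*(a) $\kappa(cx)=c\,\kappa(x)$ for every constant $c$.*

*(b) $\kappa(\operatorname{Ad}_gx)=\kappa(x)-d(x,g^{-1}dg)$ for $g\in G(F)$.*

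*(c) If $x\in\mathfrak b(F)$, then $\kappa(x)=0$.*

*(d) Let $\mathfrak p\subset\mathfrak g$ be a parabolic subalgebra with Levi factor $\mathfrak l$. If $x\in\mathfrak p(F)$ has Levi component $\bar x$, then $\kappa(x)=\kappa(\bar x)$. This value can be computed in $\mathfrak l$, and it is unchanged when a constant central element of $\mathfrak l(F)$ is added to $\bar x$.*

*Proof.* Part (a) is clear.

(b) Put $B_i=g^{-1}\partial_ig$. For $\operatorname{Ad}_gx$ we may use $\operatorname{Ad}_g(A_i+B_i)$ in (2). Thus
$$\kappa(\operatorname{Ad}_gx)=\kappa(x)-(\partial_1x,B_2)+(\partial_2x,B_1)+(x,[B_1,B_2]).$$
Now use $[B_1,B_2]=\partial_2B_1-\partial_1B_2$.

(c) Let $y\in\mathfrak b(\bar F)$ be isospectral. Its $\mathfrak h$-component $y_{\mathfrak h}$ is algebraic over the constants, so it is constant. Let $b\in B(\bar F)$ have torus component $\tau$. Then $(y,b^{-1}\partial_ib)=(y_{\mathfrak h},\tau^{-1}\partial_i\tau)$, so $d(y,b^{-1}db)=0$. Hence conjugation by $B(\bar F)$ preserves $\kappa$ on isospectral elements of $\mathfrak b(\bar F)$.

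In (1), use the Bruhat decomposition to write $g=bwb'$ with $w\in G(\mathbb C)$. The elements $x_1=\operatorname{Ad}_{b'}x_0$ and $x_2=\operatorname{Ad}_wx_1=\operatorname{Ad}_b^{-1}x$ both lie in $\mathfrak b(\bar F)$. Therefore $\kappa(x)=\kappa(x_2)=\kappa(x_1)=\kappa(x_0)=0$.

(d) We may assume $\mathfrak b\subset\mathfrak p$ and $\mathfrak h\subset\mathfrak l$. Over $\bar F$, write $x=\operatorname{Ad}_ly$ with $l$ in the Levi subgroup and $y\in\mathfrak b$. By (b) and (c),
$$\kappa(x)=-d(y,l^{-1}dl)=-d(\bar y,l^{-1}dl)=\kappa(\bar x).$$
Since $y_{\mathfrak h}$ is constant, $\bar x$ is isospectral in $\mathfrak l$. So its $A_i$ can be chosen in $\mathfrak l$. Finally, the centre of $\mathfrak l$ is orthogonal to $[\mathfrak l,\mathfrak l]$. ∎

The next lemma is the main point. It makes no regularity assumption on $x(0)$.

**Lemma 2 (specialization).** *Let $F=k((t))$, with $k\supset\mathbb C$ algebraically closed. Suppose that the $\partial_i$ preserve $k$, act termwise on series, and satisfy $\partial_it\in k$. If $x\in\mathfrak g(k[[t]])$ is isospectral, then $\kappa(x)\in k[[t]]$. If moreover $\partial_1t=\partial_2t=0$, then*
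$$\kappa(x)|_{t=0}=\kappa(x(0)).$$

*Proof.* Over some extension $k((s))$ with $s^n=t$, we have $x=\operatorname{Ad}_gy$ with $y\in\mathfrak b(k((s)))$. By the Iwasawa decomposition $G(k((s)))=G(k[[s]])\,B(k((s)))$, we may take $g\in G(k[[s]])$. Then $y\in\mathfrak b(k[[s]])$. Lemma 1 gives
$$\kappa(x)=\partial_2\beta_1-\partial_1\beta_2,\qquad\beta_i=(y,g^{-1}\partial_ig).\tag{3}$$

Since $\partial_is=\frac1ns^{1-n}\partial_it$, we have $\beta_i\in s^{1-n}k[[s]]$. The normalized trace $k((s))\to k((t))$ keeps only the exponents divisible by $n$, so it sends $\beta_i$ into $k[[t]]$. It commutes with the $\partial_i$ and fixes $\kappa(x)$. Applying it to (3) gives $\kappa(x)\in k[[t]]$.

If $\partial_it=0$, the $\partial_i$ commute with evaluation at $s=0$. Formula (3) then specializes to the same formula for $x(0)=\operatorname{Ad}_{g(0)}y(0)$. ∎

Now let $Z$ be a polydisc. Call a holomorphic map $x:Z\to\mathfrak g$ isospectral if $\chi\circ x$ is constant. Applying (2) to pairs of coordinate vector fields defines a meromorphic 2-form $\kappa(x)$ on $Z$. If $x$ takes values in one orbit $O$, then $\kappa(x)=x^*\omega_O$. In what follows, $d$ is the differential on $Z$.

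**Proposition 3.** *Let $x_z:Z\to\mathfrak g$ be isospectral maps depending holomorphically on a parameter $z$.*

*(a) The form $\kappa(x_z)$ is holomorphic on $Z$ and depends holomorphically on $z$.*

*(b) If $x_z=(z-z_0)^{-m}(\xi+O(z-z_0))$, then*
$$\kappa(x_z)=(z-z_0)^{-m}\big(\kappa(\xi)+O(z-z_0)\big).$$
*If $x_z$ is a polynomial in $z$ of degree at most $m$, so is $\kappa(x_z)$. If $x_z=x+zy$, then $\kappa(x_z)=\kappa(x)+z\kappa(y)$.*

*(c) Suppose that $x_0$ takes regular values. If $x_0$ is a constant map, then $\kappa(x_z)=O(z^2)$. In general, if $x'_z=x_z+O(z^2)$ is another isospectral family, then $\kappa(x'_z)=\kappa(x_z)+O(z^2)$.*

*Proof.* (a) Let $z$ range over a disc $V$. Compute the coefficients of $\kappa$ in the field of meromorphic functions on $Z\times V$.

Suppose a coefficient has a pole. Near a generic point, its polar set is a graph $u=c(v)$, where $u$ is one coordinate and $v$ denotes the others. Put $t=u-c(v)$. Expansion in $t$ embeds our field in $k((t))$, where $k$ is the algebraic closure of the field of meromorphic germs in $v$. The hypotheses of Lemma 2 hold, so there is no pole.

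Lemma 2 with $t=z-z_0$ shows that the value at $z=z_0$ is $\kappa(x_{z_0})$.

(b) Apply (a) and Lemma 1(a) to $(z-z_0)^mx_z$. In the polynomial case, apply them to $z^{-m}x_z$ at $z=\infty$.

(c) Near $z=0$ the spaces $[\mathfrak g,x_z]$ form a vector bundle. So the $A_i$ can locally be chosen holomorphic.

If $x_0$ is constant, then $\partial_ix_z$ is divisible by $z$, and the $A_i$ can be chosen divisible by $z$. This gives the first claim. For the second, compute modulo $z^2$:
$$\kappa(x)=-(\partial_1x,A_2)\equiv-([A_1',x],A_2)=(A_1',\partial_2x)\equiv(A_1',\partial_2x')=\kappa(x').\qquad∎$$

**Lemma 4.** *Consider finitely many commuting holomorphic functions on a connected symplectic manifold of dimension $2n$. Suppose that, within some nonempty open set, the symplectic form vanishes on every small polydisc contained in a level set. Then the functions are complete. If this holds everywhere, all level sets are Lagrangian of pure dimension $n$.*

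*Proof.* The generic rank $\rho$ is at most $n$, by commutativity. By semicontinuity, every level set has dimension at least $2n-\rho$ at each of its points. An isotropic level set has dimension at most $n$. ∎

In each application the spectral invariants span a finite-dimensional space. The letter $Z$ will always denote a small polydisc mapping to a level set.

## 3. Spin Calogero–Moser and Gaudin systems

The variables of [LX] are $q\in U$, $p\in\mathfrak h$ and $\xi=\sum_\alpha\xi_\alpha e_\alpha\in\mathfrak h^\perp$, taken modulo $T$. Here $e_\alpha$ are root vectors, and $U\subset\mathfrak h$ is a domain on which the Lax operator is defined.

Fix an adjoint orbit $O$ and a subgroup $S\subset T$. The points of $O$ with stabilizer $S$ form a symplectic manifold on which $T/S$ acts freely. Let $Y$ be a connected component of its intersection with $\mathfrak h^\perp$. By Hamiltonian reduction, $U\times\mathfrak h\times Y/T$ is symplectic. It may be non-Hausdorff, which does not affect our local arguments.

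By a *leaf* we mean any of these manifolds. The leaves of [LN], and the singular strata excluded there, are open subsets of them. With the conventions of [LN], the symplectic form pulls back to
$$d(p,dq)+\omega_O.$$

The spectral invariants commute by [LX]; see [LN, Theorem 2.2.4]. So it suffices to prove that on $Z$
$$\kappa(\xi)=-d(p,dq).\tag{4}$$

### Proof of Theorem A

**Elliptic case.** The Lax operator is
$$L(z)=p+\sum_\alpha\frac{\sigma(\alpha(q)+z)}{\sigma(\alpha(q))\sigma(z)}\,\xi_\alpha e_\alpha .$$
Modulo the periods $2\omega_1,2\omega_2$, its only pole is a simple pole at $0$ with residue $\xi$. With $\eta_j=\zeta(\omega_j)$, we have $L(z+2\omega_j)=\operatorname{Ad}_{\exp(2\eta_jq)}L(z)$. Lemma 1(b) gives
$$\kappa(L(z+2\omega_j))=\kappa(L(z))-2\eta_j\,d(p,dq).$$
Hence $\kappa(L(z))+\zeta(z)\,d(p,dq)$ is doubly periodic. By Proposition 3 it has at most one simple pole modulo periods, with residue $\kappa(\xi)+d(p,dq)$. This residue must vanish, which proves (4).

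**Trigonometric case.** Fix a standard Levi subalgebra $\mathfrak l$. The Lax operator is
$$L(z)=L_0+\xi\cot z,\qquad L_0=p+\sum_\alpha\psi_\alpha(q)\xi_\alpha e_\alpha .$$
Here $\psi_\alpha=\cot\alpha(q)$ for the roots of $\mathfrak l$. For the other roots, $\psi_\alpha=-i$ if $\alpha>0$ and $\psi_\alpha=i$ if $\alpha<0$.

The elements $L_0\pm i\xi$ lie in opposite parabolic subalgebras with Levi factor $\mathfrak l$. Their Levi components are
$$L_\pm=p+\sum_{\alpha\text{ a root of }\mathfrak l}\frac{e^{\pm i\alpha(q)}}{\sin\alpha(q)}\,\xi_\alpha e_\alpha,$$
so $L_+=\operatorname{Ad}_{\exp(2iq)}L_-$. Proposition 3(b) and Lemma 1(d),(b) give
$$2i\,\kappa(\xi)=\kappa(L_0+i\xi)-\kappa(L_0-i\xi)=\kappa(L_+)-\kappa(L_-)=-2i\,d(p,dq).$$

**Rational case.** Fix a closed symmetric set of roots $\Delta'$, and let $\mathfrak l\supset\mathfrak h$ be the corresponding reductive subalgebra. The Lax operator is
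$$L(z)=L_0+\frac\xi z,\qquad L_0=p+\sum_{\alpha\in\Delta'}\frac{\xi_\alpha}{\alpha(q)}e_\alpha\in\mathfrak l .$$
Work on the open set where $L_0$ is regular in $\mathfrak g$. It is nonempty in every leaf: take $p$ to be a large multiple of a regular element.

Since $\mathfrak l$ has rank $r$, it contains the centralizer of $L_0$. So $\operatorname{ad}L_0$ is invertible on $\mathfrak l^\perp$. The $\mathfrak l$-component of $\xi$ is $[q,L_0]$. Hence $\xi=[q+v,L_0]$ for a holomorphic map $v:Z\to\mathfrak l^\perp$. Thus
$$L_0+t\xi=\operatorname{Ad}_{\exp t(q+v)}L_0+O(t^2).$$
By Proposition 3(b),(c) and Lemma 1(b),
$$\kappa(L_0)+t\kappa(\xi)=\kappa(L_0)-t\,d(L_0,dq+dv)+O(t^2).$$
Since $(L_0,dq+dv)=(p,dq)$, this proves (4).

Lemma 4 finishes the proof in all three cases. ∎

### Proof of Theorem C

Commutativity is classical [RS]. On $Z$, the form $\kappa(L(z))$ has at most simple poles at the $z_i$, with residues $\kappa(\xi_i)$. By Proposition 3(c) it is $O(z^{-2})$ at infinity. The residue theorem gives
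$$\sum_i\kappa(\xi_i)=0.\tag{5}$$
Now apply Lemma 4. ∎

## 4. The index conjectures and geodesic flows

Let $\pi_s=\pi_0+s\pi_\infty$, $s\in\mathbb P^1$, be a pencil of skew forms of generic corank $r$ on a space of dimension $N$. By the Jordan–Kronecker theorem [Th], the space splits as $V\oplus J$, orthogonally for all $\pi_s$, with the following properties.

- A generic $\pi_s$ is nondegenerate on $J$.
- Every $\pi_s$ has corank $r$ on $V$.
- The kernels of the $\pi_s|_V$ span a subspace $\Lambda$ of dimension $(\dim V+r)/2$, which is isotropic for all $\pi_s$. Any infinitely many values of $s$ suffice to span it.

In particular,
$$\dim J=N+r-2\dim\Lambda.\tag{6}$$
Below, $N=\dim\mathfrak g$. We also use Kostant's theorem that the gradients of the $f_j$ at a regular element span its centralizer [Ko].

### Proof of Theorem D(a)

This deduction from completeness is Bolsinov's [Bol]. Fix a regular $a$. By Theorem C with $n=1$, we may replace $x$ by a conjugate at which the functions $f_j(\,\cdot+sa)$ have rank $\frac12(N-\dim\mathfrak g_x)$ along the orbit.

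For the pencil $\pi_s=(x+sa,[\ ,\ ])$, the space $\Lambda$ is spanned by the gradients of these functions. Restriction to the orbit kills exactly $\Lambda\cap\mathfrak g_x$, which has dimension $r$. So $\dim\Lambda=r+\frac12(N-\dim\mathfrak g_x)$, and (6) gives $\dim J=\dim\mathfrak g_x-r$.

This number is also the corank of $\pi_0$ on $J$. Therefore $\pi_0|_J=0$, the form $\pi_\infty$ is nondegenerate on $J$, and $\mathfrak g_x=(\Lambda\cap\mathfrak g_x)\oplus J$. Thus $(a,[\ ,\ ])$ has corank $r$ on $\mathfrak g_x$, and $\operatorname{ind}\mathfrak g_x\le r$.

Conversely, for any regular $a$, the $r$-dimensional space $\Lambda\cap\mathfrak g_x$ lies in the kernel of $\pi_\infty|_{\mathfrak g_x}$. So $\operatorname{ind}\mathfrak g_x\ge r$. ∎

### Periodic gradings

We now regard $x$ as an element of $\mathfrak g^*$. The definition $\kappa(x)=x([A_1,A_2])$ then needs no invariant form, and it is preserved by all automorphisms of $\mathfrak g$.

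Let $\varphi_t$ act on $\mathfrak g_j$ by $t^j$, so that $\theta=\varphi_\epsilon$ for a primitive $m$-th root of unity $\epsilon$. Put $x(t)=x\circ\varphi_t$. Let $\mathcal Z(\theta)$ be the algebra generated by the spectral invariants of $x(t)$, as in [PY2]. It consists of $\mathfrak g_0$-invariants, since $\varphi_t$ commutes with $\operatorname{ad}\mathfrak g_0$.

Write $[\ ,\ ]=[\ ,\ ]_{(0)}+[\ ,\ ]_{(\infty)}$, where the first term is the bracket of $\mathfrak g_{(0)}$. Put
$$\pi_s=x\big([\ ,\ ]_{(0)}+s[\ ,\ ]_{(\infty)}\big).$$
For $s=t^{-m}$ we have $\pi_s(\varphi_tA,\varphi_tA')=x(t)([A,A'])$. So for regular $x$ the pencil has generic corank $r$, and $\Lambda$ is spanned by the differentials of $\mathcal Z(\theta)$ at $x$. Since $\Lambda$ is isotropic for $\pi_1$, the algebra $\mathcal Z(\theta)$ is Poisson commutative.

**Lemma 5.** *If $\mathcal Z(\theta)$ is constant along $x:Z\to\mathfrak g^*$, then $x|_{\mathfrak g_0}$ is isospectral for $\mathfrak g_0$, and $\kappa(x)=\kappa(x|_{\mathfrak g_0})$.*

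*Proof.* By Proposition 3(b), $\kappa(x(t))$ is a polynomial in $t$ of degree less than $m$. It is invariant under $t\mapsto\epsilon t$, because $x(\epsilon t)=x(t)\circ\theta$. So it is independent of $t$, and $\kappa(x)=\kappa(x(0))$.

The functional $x(0)$ is $x|_{\mathfrak g_0}$ extended by zero. By the grading, its $A_i$ may be replaced by their $\mathfrak g_0$-components. This gives both assertions. ∎

### Proof of Theorem D(b)

Let $e=\dim\mathfrak g_0-\operatorname{rk}\mathfrak g_0$, and take $x$ generic. Near $x$, the level set of $\mathcal Z(\theta)$ is a manifold of dimension $N-\dim\Lambda$.

By Lemma 5, the map $y\mapsto(y,y|_{\mathfrak g_0})$ embeds this manifold in a product $O\times O_0$ of regular orbits. Its image is isotropic for $\omega_O-\omega_{O_0}$. Hence
$$N-\dim\Lambda\le\tfrac12(N-r+e).$$
By (6), $\dim J\le e$.

On the other hand, $\ker\pi_\infty=(\Lambda\cap\ker\pi_\infty)\oplus\ker(\pi_\infty|_J)$. The first summand lies in the kernel of the restriction of $\pi_1$ to $\ker\pi_\infty$. Now $\mathfrak g_0\subset\ker\pi_\infty$, and $\pi_1$ has rank $e$ on $\mathfrak g_0$. Therefore $\dim\ker(\pi_\infty|_J)\ge e$.

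It follows that $\pi_\infty|_J=0$. So $\pi_0$ is nondegenerate on $J$, and $\pi_0$ has corank $r$. For generic $x$ this corank is $\operatorname{ind}\mathfrak g_{(0)}$. ∎

The proof also gives $\operatorname{trdeg}\mathcal Z(\theta)=\frac12(N+r-e)$. This was obtained in [PY2] assuming the conjecture.

### Proof of Theorem E

Let $G$ and $K_{\mathbb C}$ be the complexifications, and let $\mathfrak k^\perp\subset\mathfrak g^*$ be the annihilator of $\mathfrak k_n$. The symplectic form of $T^*(G/K_{\mathbb C})$ pulls back to $d(x,g^{-1}dg)$ on $G\times\mathfrak k^\perp$. The moment map is $\operatorname{Ad}_gx$.

Take the following functions:

- the elements of $\mathcal Z(\theta_i)$, evaluated on $x|_{\mathfrak k_{i-1}}$, for $1\le i\le n$;
- the functions $f_j(\operatorname{Ad}_gx+za)$, where $a\in\mathfrak k_0$ is regular.

The first family is commutative and $K$-invariant, because $\mathcal Z(\theta_i)$ is commutative and commutes with all functions of $x|_{\mathfrak k_i}$. It gives $G$-invariant functions on the cotangent bundle, so it commutes with the second family. The Hamiltonian of a normal metric is a quadratic invariant of $\mathfrak g$, so it lies in the algebra they generate.

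On a level set, Lemma 5 gives $\kappa(x)=\kappa(x|_{\mathfrak k_1})=\dots=\kappa(x|_{\mathfrak k_n})=0$. Also $\kappa(\operatorname{Ad}_gx)=0$ by (5). Lemma 1(b) now gives $d(x,g^{-1}dg)=0$. So the functions are complete.

It remains to check reality. The second family, and $\mathcal Z(\theta_i)$ for $i<n$, are defined over $\mathbb R$. At the last step the $\mathfrak g_0$-component of $x$ vanishes, and complex conjugation exchanges the eigenspaces $j$ and $m-j$. So for real $x$,
$$\overline{x(t)}=\bar t^{\,m}x(1/\bar t).$$
The algebra of integrals is therefore stable under conjugation, and is generated by real functions. These are complete on $T^*(G_c/K)$, which is a Zariski dense real form.

Finally, let $K$ have maximal rank. By [BdS], $\operatorname{Lie}K$ is the fixed algebra of the centre of $K$. The image of this centre in the adjoint group is a product $A'\times A''$. Here $A'$ is a torus times a finite 2-group, and $A''$ has odd order.

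Elements of 2-power order are dense in $A'$. So $A'$ has the same fixed algebra as some finite abelian 2-group, and a composition series of that group gives a chain of involutions. For simple $G_c$, the list in [BdS] shows that $A''$ is cyclic, except for $4A_2\subset E_8$. A generator of $A''$ gives the last automorphism. ∎

## 5. Hitchin systems

We use the standard description of the leaves by Hamiltonian reduction [Bot, Ma, BLP, LOZ]. A leaf $M$ is a connected component of the locus with fixed orbits $O_i$. It is a smooth symplectic algebraic variety, and it carries a universal family étale locally.

Choose a point $o\notin D$ and a small disc around it with coordinate $u$. By Grauert's theorem, a family of bundles over a polydisc can be trivialized over $C\setminus\{o\}$ and over this disc. Let $\phi$ and $\phi_o=\Phi\,du$ be the Higgs field in the two frames. Then $\phi=\operatorname{Ad}_g\phi_o$, where $g$ is the transition function. Up to an overall sign, the symplectic form is
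$$\omega=\sum_i\omega_{O_i}-d\operatorname{Res}_o(\phi_o,g^{-1}dg).\tag{7}$$
Here $\omega_{O_i}$ is pulled back by the polar part of $\phi$, and $\operatorname{Res}_o$ is a contour integral.

The Hitchin map is
$$h=\chi(\phi):M\to\mathcal A=\bigoplus_jH^0\big(C,\Omega_C(D)^{\otimes\deg f_j}\big).$$
Let $\mathcal V$ be the space of tuples $c=(c_j)$ with $c_j\in u^{-1}\mathbb C[u^{-1}]$. Every linear function on $\mathcal A$ has the form
$$F_c=\operatorname{Res}_o\sum_jc_jf_j(\Phi)\,du .$$

Put $\nabla_c(\Phi)=\sum_jc_j\nabla f_j(\Phi)$. These elements commute with $\Phi$ and with each other. So the regluings
$$g\mapsto g\exp\nabla_c(\Phi),\qquad\phi,\ \phi_o\ \text{unchanged},\tag{8}$$
define an action of $\mathcal V$ on the set of isomorphism classes of all Higgs bundles, stable or not.

Contracting (7) with the generator of (8) gives $\operatorname{Res}_o(d\phi_o,\nabla_c(\Phi))=dF_c$. So (8) is the Hamiltonian flow of $F_c$, up to sign. It preserves $h$, and hence the $F_c$ commute.

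### Proof of Theorem B(a)

Consider a family over $Z$ with $h$ constant. For $\phi=x\,dz$ in a local coordinate, put $\kappa(\phi)=\kappa(x)\,dz$. By Lemma 1(a) and Proposition 3, this is a meromorphic differential on $C\setminus\{o\}$ with values in 2-forms on $Z$. Its poles lie on $D$.

Since $\kappa(\phi_o)$ is holomorphic on the disc, Lemma 1(b) gives
$$\operatorname{Res}_o\kappa(\phi)=-d\operatorname{Res}_o(\phi_o,g^{-1}dg).$$
We claim that
$$\operatorname{Res}_{z_i}\kappa(\phi)=\omega_{O_i}.\tag{9}$$
Granting this, the residue theorem and (7) give $\omega|_Z=0$, and Lemma 4 proves (a).

Under a formal change of frame $\gamma$ at $z_i$, both sides of (9) change by $-d\operatorname{Res}(\phi,\gamma^{-1}d\gamma)$. For the right side, this is the computation of Lemma 1(b) applied to the coadjoint orbit $O_i$. So we may assume that the polar part is constant on $Z$ and equal to
$$dQ+\xi\,\frac{dt}t=\Big(\sum_{k=2}^{m_i}q_kt^{-k}+\xi t^{-1}\Big)dt .$$

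Let $\mathfrak l_k$ be the centralizer of $q_k,\dots,q_{m_i}$, with $\mathfrak l_{m_i+1}=\mathfrak g$. Suppose that $\phi$ takes values in $\mathfrak l_{k+1}$. For $A\in\mathfrak l_{k+1}$ and $j\ge0$, conjugation by $\exp(t^{k+j}A)$ adds $[A,q_k]$ to the coefficient of $t^j$ and fixes all lower coefficients. Since $\mathfrak l_{k+1}=\mathfrak l_k\oplus[\mathfrak l_{k+1},q_k]$, we can make $\phi$ take values in $\mathfrak l_k$.

Descending on $k$, we reach a formal frame in which
$$\phi=dQ+y(t)\frac{dt}t,\qquad y(t)\in\mathfrak l_2[[t]],\quad y(0)=\xi.\tag{10}$$
By Lemma 1(d),(a), $\kappa(\phi)=\kappa(y)\,dt/t$. By Lemma 2 its residue is $\kappa(\xi)$, which is zero because $\xi$ is constant. The right side of (9) also vanishes in this frame. ∎

### Proof of Theorem B(b)

We adapt abelianization by cameral covers [Fa, Do]. Let $\mathcal B$ be the closure of $h(M)$ and let $\dim M=2n$. By (a), $\dim\mathcal B=n$. Take a generic $b\in\mathcal B$. Then $\mathcal B$ is smooth at $b$, and $h$ is a submersion along $h^{-1}(b)$.

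**Step 1: eigenvalues.** Over the algebraic closure of $\mathbb C(\mathcal B)$, choose a smooth connected finite cover $\tilde C\to C$ and an $\mathfrak h$-valued meromorphic differential $\lambda$ on $\tilde C$ whose invariants $\chi(\lambda)$ give the generic point of $\mathcal B$.

Spreading out gives a holomorphic family $(\tilde C_{b'},\lambda_{b'})$ for $b'$ near the generic point $b$. We may assume that locally the cover is $z=a(b')+s^k$, with $a$ holomorphic, and constant above $D$. We may also assume that the centralizer $\mathfrak m$ of $\lambda_{b'}$ is independent of $b'$. It is a Levi subalgebra, and $\lambda$ takes values in its centre $\mathfrak z$.

For $v\in T_b\mathcal B$, let $\dot\lambda$ be the derivative of $\lambda$ along $v$, taken at a fixed point of $C$. We claim that $\dot\lambda$ is holomorphic on $\tilde C$.

Away from $D$ we have $\lambda=Y(s,b')\,dz$. The function $Y$ is holomorphic, because its invariants are. So
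$$\dot\lambda=(\partial_vY)\,dz-(\partial_va)(\partial_sY)\,ds$$
is holomorphic there.

Above $z_i$, formula (10) shows that the polar part of $\lambda$ is a Weyl conjugate of $dQ+\xi'\,dt/t$. Here $\xi'\in\mathfrak h$ is conjugate to the semisimple part of $\xi$. There are finitely many possibilities, so the polar part does not vary with $b'$. This proves the claim.

**Step 2: abelianization.** Fix a faithful representation of $G$. Remove from $\tilde C$ the points above $D$, the ramification points, and the points where distinct eigenvalues of $\lambda$ collide. Call the rest $\tilde C^\circ$. Choose $o$ so that all its preimages lie in $\tilde C^\circ$.

Let $(E,\phi)$ be any Higgs bundle with $\chi(\phi)=b$. On $\tilde C^\circ$, the semisimple part of $\phi$ is a polynomial in $\phi$ with regular coefficients. The frames in which it equals $\lambda$ form a reduction of $E$ to the Levi subgroup with Lie algebra $\mathfrak m$.

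Choose a parabolic subgroup $P$ with this Levi factor. The induced $P$-reduction extends to $\tilde C$, since $G/P$ is projective. Let $\operatorname{ab}(E,\phi)$ be the associated bundle for the torus $P/[P,P]$. It lies in a product $\mathcal P$ of copies of $\operatorname{Pic}\tilde C$, whose Lie algebra is $H^1(\tilde C,\mathcal O)\otimes\mathfrak z$.

In a Levi frame near a point above $o$, write $\lambda=\Psi\,du$ and $\Phi=\Psi+\nu$, with $\nu\in\mathfrak m$ nilpotent. Then $\nabla_c(\Phi)\in\mathfrak m$. Its $\mathfrak z$-component is $\nabla_c(\Psi)$, because $f_j(y+\nu)=f_j(y)$ for all $y\in\mathfrak z$.

So the regluing (8) translates $\operatorname{ab}(E,\phi)$ by $\exp\ell(c)$. Here $\ell(c)\in H^1(\tilde C,\mathcal O)\otimes\mathfrak z$ is, up to sign, the class of the principal parts $\nabla_c(\Psi)$ at the points above $o$. The Serre pairing gives
$$\langle\ell(c),\dot\lambda\rangle=\pm\sum_{\tilde o\mapsto o}\operatorname{Res}_{\tilde o}\big(\nabla_c(\Psi),\dot\lambda\big)=\pm\deg(\tilde C/C)\,dF_c(v).$$
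Choose a subspace $\mathcal V_0\subset\mathcal V$ that $c\mapsto dF_c$ maps isomorphically onto $T_b^*\mathcal B$. The formula shows that $\ell$ is injective on $\mathcal V_0$.

**Step 3: the fibre.** Let $X$ be a component of $h^{-1}(b)$. The Hamiltonian fields from $\mathcal V_0$ form a basis of each tangent space of $X$. So $X$ lies in one $\mathcal V_0$-orbit. It is thereby an open subset of $\mathcal V_0/\Gamma$, where the stabilizer $\Gamma$ is discrete. By Step 2, $\operatorname{ab}$ is an affine immersion of $\mathcal V_0/\Gamma$ into $\mathcal P$.

The map $\operatorname{ab}$ is algebraic on a dense Zariski open subset of $X$. Indeed, étale locally on $X$, the $P$-reduction is a rational section of a projective fibration over $X\times\tilde C$. Its indeterminacy locus has codimension at least two, so it does not dominate $X$.

Hence the Zariski closure $A$ of $\operatorname{ab}(X)$ has dimension $n$. It is also the Zariski closure of a coset of $\exp\ell(\mathcal V_0)$, so it is a translate of an abelian subvariety. Thus $\mathcal V_0/\Gamma\to A$ is a covering.

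Choose dense Zariski open sets $X^\circ\subset X$ and $A^\circ\subset A$ such that $X^\circ\to A^\circ$ is finite and étale. Then $X^\circ$ is open and closed in the preimage of $A^\circ$ in $\mathcal V_0/\Gamma$. That preimage is connected, so it equals $X^\circ$.

The covering is therefore finite, and $\mathcal V_0/\Gamma$ is an abelian variety. The inclusion of $X$ in it is holomorphic, injective and birational. By Zariski's main theorem it is an open immersion. The flows are translations by construction. ∎

## 6. A counterexample with a double pole

In $\mathfrak{gl}_9=\mathfrak{gl}_3\otimes\mathfrak{gl}_3$, consider the polar part
$$\phi_0=(E_{13}z^{-2}+E_{21}z^{-1})\otimes I_3 .$$
Let $O$ be its coadjoint orbit under $GL_9(\mathbb C[z]/z^2)$.

**Proposition 6.** *For every $a\in\mathfrak{gl}_9$, the spectral invariants of $L=a+\phi$, $\phi\in O$, are not complete on $O$.*

*Proof.* The dimension of $O$ is nine times the rank of the map
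$$(A,A')\mapsto\big([A,E_{13}],\ [A,E_{21}]+[A',E_{13}]\big)$$
on $\mathfrak{gl}_3\oplus\mathfrak{gl}_3$. The first component has rank 4. On its kernel, the image of the second component contains
$$[\mathfrak{gl}_3,E_{13}]=\langle E_{12},E_{13},E_{23},E_{11}-E_{33}\rangle.$$
It also contains $[E_{22},E_{21}]=E_{21}$ and $[E_{12},E_{21}]=E_{11}-E_{22}$. So the rank is at least 10, and $\dim O\ge90$.

Near $z=0$, the matrix $L$ is conjugate to $\phi_0+R(z)$ with $R$ holomorphic. Conjugating further by $\operatorname{diag}(z,z,1)\otimes I_3$ leaves at most a simple pole. Hence $\operatorname{tr}L^j$ is a polynomial of degree at most $j$ in $1/z$, with constant term $\operatorname{tr}a^j$. Moreover $\operatorname{tr}L$ is constant. So there are at most $2+3+\dots+9=44<45$ independent spectral invariants. ∎

To obtain a Hitchin leaf, take $a$ regular and diagonal. The moment map of the diagonal torus then consists of spectral invariants. For generic $\phi$, no proper nonzero coordinate subspace is invariant under $L$, so $L\,dz$ is a stable Higgs field on the trivial bundle over $\mathbb P^1$. The reductions of this open part of $O$ by the torus are open subsets of Hitchin leaves for $D=2\cdot0+2\cdot\infty$. By Proposition 6, their generic Hitchin fibres are not isotropic.
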